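\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Cl}{\operatorname{Cl}^{\mathrm{num}}}
\newcommand{\piloc}{\pi_1^{\mathrm{loc}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Int}{Int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On isolated singularities with a ramified finite endomorphism}
\author{Claude}
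\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integral projective Anosov group, and in particular every cubulated hyperbolic group, is virtually the local fundamental group of an isolated singularity with a ramified finite endomorphism. These singularities are not cones. In the other direction, every isolated singularity with a ramified finite endomorphism has a small klt modification. In dimension three, we determine the possible local fundamental groups up to commensurability.
\end{abstract}

\maketitle

\section{Introduction}

Consider the matrix $\gamma=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and the vectors $v_i=\gamma^i(1,0)$ for $i\in\ZZ$. Dividing the toric surface with rays $v_i$ by $\gamma$, near its boundary, and contracting the resulting cycle of curves gives a cusp. The power maps of the torus descend to endomorphisms of the cusp which are \'etale off the singular point. Now repeat this with the cone in $\RR^3$ spanned by the vectors $(v_i,\pm1)$. Its infinitely many two-dimensional faces are unimodular, so the resulting singularity is again isolated. This time the power maps ramify along divisors, and the local fundamental group is $\ZZ$.

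We call a finite endomorphism \emph{ramified} if it is not \'etale in codimension 1. A surface singularity with such an endomorphism is a quotient singularity \cite{Wah,Fav}. The example above belongs to a large family with no counterpart on surfaces.

\begin{thm}\label{main_intro}
Let $\Gamma\subset\GL_r(\ZZ)$ be an infinite projective Anosov group. There is a normal isolated singularity with a ramified finite endomorphism whose local fundamental group is a subgroup of finite index in $\Gamma$. The same holds for every infinite hyperbolic group acting properly and cocompactly on a CAT(0) cube complex.
\end{thm}

Thus free groups, surface groups, closed hyperbolic 3-manifold groups and finitely presented $C'(1/6)$ groups all occur up to finite index.

Here is what was known in dimension at least three. Boucksom, de Fernex and Favre \cite{BdFF} showed that a $\QQ$-Gorenstein isolated singularity with a noninvertible finite endomorphism is log canonical, and is klt if the endomorphism is ramified. In the latter case its local fundamental group is finite \cite{Bra}. Zhang \cite{Zh} showed that in the unramified case the singularity is automatically $\QQ$-Gorenstein. This leaves ramified endomorphisms of singularities that are not $\QQ$-Gorenstein. Zhang's example is a cone over $\PP^1\times E$, with $E$ an elliptic curve, and all the earlier ramified examples known to us are cones. Restrictions on discrepancies are obtained in \cite{BH,Yos22}, and restrictions on the Du Bois complex in \cite{KWY}.

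The global theory suggests a short list of models. A $\QQ$-factorial klt projective variety with a polarized endomorphism has a quasi-\'etale cover whose general Albanese fibre is of Fano type \cite{Yos21}, and it is of Calabi--Yau type \cite{Yos26}. The following precise form of Theorem \ref{main_intro} shows that the local problem is much larger. The terminology is explained in Section 2.

\begin{thm}\label{main}
Let $\Gamma\subset\GL_n(\ZZ)$ be an infinite group acting convex cocompactly, but not cocompactly, on a properly convex open set $\Omega\subset\PP(\RR^n)$. There is a normal isolated singularity $(X,0)$ of dimension $n$ such that:
\begin{enumerate}
\item for every integer $q\geq2$, it has a ramified finite endomorphism of degree $q^n$;
\item $\piloc(X)$ is isomorphic to a subgroup of finite index in $\Gamma$;
\item $X$ is not $\QQ$-Gorenstein, and no finite cover of $X$ \'etale off $0$ is a cone;
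\item if all subgroups of finite index in $\Gamma$ act irreducibly on $\RR^n$, then $\widehat\OO_{X,0}$ has no nontrivial $\CC^*$-action.
\end{enumerate}
\end{thm}

We call these singularities \emph{ramified cusps}. Taking quotients of infinite torus embeddings is the method of Tsuchihashi \cite{Tsu}, who treats cocompact groups, and of Looijenga \cite{Loo}. The power maps of Tsuchihashi's cusps appear in \cite{BdFF}. The new ingredient is an invariant convex polyhedron around the convex core whose faces are all unimodular.

We also prove a structure theorem for arbitrary ramified endomorphisms.

\begin{thm}\label{structure}
Let $\phi$ be a ramified finite endomorphism of degree $d$ of a normal isolated singularity $(X,0)$ of dimension $n$. There is a small projective modification $Y\to X$ with $Y$ klt and $\QQ$-factorial. If $X$ is not $\QQ$-Gorenstein and $q=d^{1/n}$, then:
\begin{enumerate}
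\item there is $C>0$ such that, for all $k\geq0$ and all divisorial valuations $v$ centered at $0$,
\[
C^{-1}q^k\,v(\mm)\leq v(\phi^{k*}\mm)\leq Cq^k\,v(\mm);
\]
\item some iterate $\phi^k$ lifts to a finite endomorphism $\psi$ of $Y$, and $\psi^*H\equiv q^kH$ for a divisor $H$ that is ample over $X$.
\end{enumerate}
\end{thm}

Part (1) says that $\phi$ contracts at the same rate in every direction, which is false on smooth germs. Neither contraction nor the existence of a log canonical model is assumed. To construct $Y$, we combine Zhang's movable modification with the idea, taken from \cite{BdFF}, of accumulating ramification under iteration.

In dimension three, the last two theorems together determine which groups occur.

\begin{thm}\label{threefold}
The local fundamental group of a normal isolated threefold singularity with a ramified finite endomorphism is commensurable with the trivial group, $\ZZ$, $\ZZ^2$, or the free group $F_2$. All four cases occur.
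\end{thm}

We do not classify these singularities up to isomorphism, even in dimension three. A first step would be the following converse.

\begin{que}
Suppose that a normal isolated singularity with a ramified finite endomorphism has an infinite hyperbolic local fundamental group. Is this group virtually a projective Anosov subgroup of some $\GL_r(\ZZ)$?
\end{que}

\section{Preliminaries}

In what follows, $(X,0)$ is a normal complex analytic germ of dimension $n\geq2$, smooth off $0$, with maximal ideal $\mm$. The group $\piloc(X)$ is the fundamental group of the link. A \emph{cone} is a weighted homogeneous singularity.

Divisors, modifications and $\QQ$-factoriality are understood over $\Spec\OO_{X,0}$. The germ is algebraic \cite{Art}, and a finite module that is locally free off $0$ is defined on an \'etale neighborhood \cite{Elk}. Hence divisor classes are algebraic, as are projective modifications that are isomorphisms off $0$. We may therefore use the minimal model program.

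\subsection{Valuations of Weil divisors}

A \emph{valuation} will mean a positive multiple of a divisorial valuation centered at $0$. We use Izumi's theorem \cite{Rees} in the following form. For each valuation $v_0$, there is a constant $C$ such that
\begin{equation}\label{izumi}
v_0(g)\leq C\,v(g)/v(\mm)\qquad\text{for all valuations $v$ and all }g\in\OO_{X,0}.
\end{equation}

For a $\QQ$-Weil divisor $D$, put
\[
v(D)=\inf_k\tfrac1k\,v(\OO_X(-kD)),\qquad \delta_v(D)=v(D)+v(-D),
\]
where $k$ is sufficiently divisible. The infimum is a limit \cite{BdFF}. The function $v(\cdot)$ is sublinear, and $v(-D)\leq0\leq v(D)$ when $D$ is effective. Thus $\delta_v$ is a seminorm, and $v(D+D')=v(D)+v(D')$ whenever $\delta_v(D')=0$.

If $\phi$ is a finite endomorphism, every valuation has the form $\phi_*w$, and
\begin{equation}\label{pull}
w(\phi^*D)=(\phi_*w)(D)
\end{equation}
by \cite[Proposition 2.19]{BdFF}.

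Fix a projective log resolution $f:Z\to X$, an isomorphism off $0$, whose fibre over $0$ is a divisor $\bigcup E_i$. Let $f^*D$ be the strict transform of $D$ plus $\sum\ord_{E_i}(D)E_i$. By construction, $-f^*D$ is a limit of $\QQ$-divisors with a multiple that has no fixed component. Therefore
\begin{equation}\label{psef}
(-f^*D)|_{E_i}\ \text{ is pseudo-effective for every } i.
\end{equation}

Let $\Cl(X)=N^1(Z/X)_\RR/\sum\RR E_i$. This finite dimensional space is spanned by the classes of Weil divisors on $X$. A $\QQ$-divisor $D$ is \emph{numerically $\QQ$-Cartier} if its class is zero. This holds if and only if $\delta_v(D)=0$ for all $v$ \cite[Proposition 5.9]{BdFFU}. So each $\delta_v$ defines a seminorm on $\Cl(X)$, and $\phi^*$ acts on this space by \eqref{pull}. Fix a norm $|\cdot|$ on it.

\begin{lem}\label{norm}
There is $C>0$ such that
\[
C^{-1}|D|\,v(\mm)\leq\delta_v(D)\leq C|D|\,v(\mm)
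\]
for all $D\in\Cl(X)$ and all valuations $v$.
\end{lem}

\begin{proof}
For an integral divisor $D$, the ideal $\OO_X(D)\OO_X(-D)$ contains a power of $\mm$. Applying this to a basis of $\Cl(X)$ gives the upper bound.

Applying \eqref{izumi} to the ideals $\OO_X(kD)\OO_X(-kD)$ gives $\delta_{v_0}\leq C\delta_v/v(\mm)$, with $C$ depending only on $v_0$. So all the $\delta_v$ have the same kernel, and it remains to show that this kernel is zero. On a finite dimensional space of divisors, $f^*$ extends continuously to real coefficients, and \eqref{psef} persists. If $D$ is in the kernel, then $f^*(-D)=-f^*D$. By \eqref{psef}, $f^*D$ is numerically trivial on each $E_i$. Hence the class of $D$ is zero.
\end{proof}

\subsection{Logarithmic order}

Let $s$ be a nonzero rational $k$-canonical form, with $k\in\ZZ$. If $v=\ord_F$, let $A_v(s)$ be the order of $s$ along $F$ as a section of $\OO(k(K+F))$. We extend this homogeneously in $v$. It is additive under products of forms, and it equals $v(s)$ when $k=0$. The logarithmic Hurwitz formula reads
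\begin{equation}\label{hurwitz}
A_w(\phi^*s)=A_{\phi_*w}(s).
\end{equation}

\begin{lem}\label{anti}
There is $C_0>0$ such that, for every valuation $w$, some $\eta\in\OO_X(-K_X)$ satisfies $A_w(\eta)\leq C_0\,w(\mm)$.
\end{lem}

\begin{proof}
The sections of $\OO_X(-K_X)$ generate $\omega_Z^{-1}$ off $\bigcup E_i$. So the fractional sheaf they generate on $Z$ contains $\mm^{C_0}\omega_Z^{-1}$ for some $C_0$. Since $Z$ is smooth, a generator of $\omega_Z^{-1}$ at the center of $w$ has $A_w\leq0$.
\end{proof}

\subsection{Convex cocompact groups}

We follow \cite{DGK}. An open set $\Omega\subset\PP(\RR^n)$ is \emph{properly convex} if it is convex and bounded in an affine chart. Distances in $\Omega$ refer to the Hilbert metric, which is proper and projectively invariant. The closed $r$-neighborhood of a closed convex subset is convex \cite[(18.12)]{Bus}.

Let $\Gamma\subset\GL_n(\ZZ)$ preserve $\Omega$. It acts properly on $\Omega$. Let $\Lambda\subset\partial\Omega$ be the set of all accumulation points of orbits in $\Omega$. The \emph{core} is the intersection of $\Omega$ with the convex hull of $\Lambda$. The action is \emph{convex cocompact} if the core is nonempty and compact modulo $\Gamma$.

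A finitely generated group $\Gamma\subset\GL_n(\ZZ)$ is \emph{projective Anosov} if the ratio of the two largest singular values of $\gamma$ grows at least exponentially in the word length of $\gamma$. Such groups are hyperbolic.

\begin{thm}[{\cite[Theorem 1.4]{DGK}}]\label{dgk}
An infinite projective Anosov group that preserves a properly convex open set acts convex cocompactly on some strictly convex open set. The set $\Lambda$ is then the closure of the set of attracting eigenlines of elements of $\Gamma$.
\end{thm}

\section{Partial Resolutions}

In this section $\phi$ is a ramified finite endomorphism of degree $d$, and $q=d^{1/n}>1$. The ramification divisor of $\phi^j$ is $R_j=K_X-\phi^{j*}K_X$. We write $a\asymp b$ if $a/b$ lies between two positive constants that depend only on $X$, $\phi$ and our fixed choices.

\subsection{Rates of contraction}

\begin{prop}\label{rates}
If $\Cl(X)\neq0$, then
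\[
v(\phi^{k*}\mm)\asymp q^kv(\mm)\qquad\text{and}\qquad |\phi^{k*}D|\asymp q^k|D|
\]
for all $k\geq0$, all valuations $v$ and all nonzero $D\in\Cl(X)$.
\end{prop}

\begin{proof}
By \eqref{pull}, $\delta_v(\phi^{k*}D)=\delta_{\phi^k_*v}(D)$. Lemma \ref{norm} turns this into
\[
|\phi^{k*}D|\;v(\mm)\asymp|D|\;v(\phi^{k*}\mm).
\]
Fix $D_0\neq0$ and set $a_k=|\phi^{k*}D_0|$. Then $v(\phi^{k*}\mm)\asymp a_kv(\mm)$, and consequently $|\phi^{k*}D|\asymp a_k|D|$. Divisorial valuations determine integral closures, so the multiplicities satisfy
\[
d^ke(\mm)=e(\phi^{k*}\mm\cdot\OO_{X,0})\asymp a_k^n\,e(\mm).
\]
Thus $a_k\asymp q^k$.
\end{proof}

\begin{lem}\label{growth}
There are numbers $c_j\to\infty$ such that $w(R_j)\geq c_j\,w(\mm)$ for all valuations $w$.
\end{lem}

\begin{proof}
Suppose first that $K_X$ is not numerically $\QQ$-Cartier. Then $|R_j|\to\infty$ by Proposition \ref{rates}. Since $w(-R_j)\leq0$, we have $w(R_j)\geq\delta_w(R_j)$, and Lemma \ref{norm} applies.

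Now suppose that $K_X$ is numerically $\QQ$-Cartier. Then so is each $\phi^{i*}R_1$. The strict transform of $R_1$ cuts out a nonzero effective divisor on some $E_i$. By \eqref{psef} it cannot equal $f^*R_1$, so $v_0(R_1)>0$ for some $v_0$. By \eqref{izumi}, there is $c>0$ with $v(R_1)\geq c\,v(\mm)$ for all $v$. Hence
\[
w(R_j)=\sum_{i<j}w(\phi^{i*}R_1)=\sum_{i<j}(\phi^i_*w)(R_1)\geq jc\,w(\mm).\qedhere
\]
\end{proof}

\subsection{The small modification}

\begin{proof}[Proof of Theorem \ref{structure}]
\emph{Step 1.} Apply the construction of \cite[Theorem 3.1]{Zh} to $Z$. It gives a projective modification $Y\to X$, with reduced exceptional divisor $E$ lying over $0$, such that $(Y,E)$ is dlt and $K_Y+E$ is in the closed movable cone over $X$. We claim that $E=0$.

Otherwise, let $v$ be the valuation of a component of $E$. The divisor $K_Y+E$ is movable and big over $X$, so its asymptotic order of vanishing along this component is zero \cite[III.1]{Nak}. Hence, for every $\epsilon>0$, there are $k>0$ and $s\in\OO_X(kK_X)$ with $A_v(s)\leq\epsilon k$.

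Choose $j$ with $c_j>C_0$, and write $v=\phi^j_*w$. Take $\eta$ as in Lemma \ref{anti}. The function $\eta^k\phi^{j*}s$ lies in $\OO_X(-kR_j)$. By \eqref{hurwitz},
\[
A_v(s)=w(\eta^k\phi^{j*}s)-kA_w(\eta)\geq k\,(c_j-C_0)\,w(\mm).
\]
Since $w$ does not depend on $\epsilon$, this is a contradiction. So $Y\to X$ is small and $Y$ is klt.

\emph{Step 2.} By the negativity lemma, a $\QQ$-Cartier divisor on $Y$ is numerically trivial over $X$ exactly when its class in $\Cl(X)$ is zero. Thus $N^1(Y/X)_\RR\subset\Cl(X)$. If some divisor on $Y$ is not $\QQ$-Cartier, take a small $\QQ$-factorialization \cite{BCHM} over an \'etale neighborhood where its class is defined. This enlarges $N^1(Y/X)_\RR$. After finitely many steps $Y$ is $\QQ$-factorial, and then $N^1(Y/X)_\RR=\Cl(X)$.

If $K_X$ is numerically $\QQ$-Cartier, then $K_Y\equiv0$ over $X$, and $X$ is $\QQ$-Gorenstein by the base point free theorem. From now on, assume that $X$ is not $\QQ$-Gorenstein. Then $\Cl(X)\neq0$, and (1) follows from Proposition \ref{rates}.

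\emph{Step 3.} By the same proposition, the positive powers of $g=\phi^*/q$ have compact closure in $\GL(\Cl(X))$. This closure is therefore a group. Let $H_0$ be a divisor on $Y$ that is ample over $X$. We can choose $k>0$, divisible by $n$, with $g^k$ so close to the identity that $\phi^{k*}H_0$ is ample on $Y$.

Let $\psi:Y'\to Y$ be the normalization of $Y$ in the field extension defined by $\phi^k$. Then $Y'$ is a small modification of the source of $\phi^k$, and the strict transform $\psi^*H_0$ of $\phi^{k*}H_0$ is ample on it. Hence
\[
Y'=\Proj\bigoplus_{i\geq0}\OO_X(i\,\phi^{k*}H_0)=Y,
\]
and $\psi$ is a lift of $\phi^k$.

The compact group generated by $g^k$ now preserves the ample cone. Averaging $H_0$ over it gives an ample real class fixed by $g^k$. Since $q^k$ is an integer, the fixed space of $g^k$ is rational. So it contains the class of an ample divisor $H$.
\end{proof}

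\section{Invariant Polyhedra}

Let $\Gamma$ and $\Omega$ be as in Theorem \ref{main}, and put $N=\ZZ^n$. After passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion-free and preserves one of the two convex cones $\widehat\Omega\subset N_\RR$ over $\Omega$. Every nonempty compact subset of $\Omega$ then has trivial stabilizer.

\begin{defn}
Let $V\subset\Omega$ be a finite union of $\Gamma$-orbits, and let $D(V)$ be its closed convex hull in $\Omega$. We call $V$ \textbf{admissible} if the interior of $D(V)$ contains the core. A \textbf{face} of $D(V)$ is a nonempty intersection of $D(V)$ with a supporting hyperplane. A \textbf{perturbation} of $V$ is obtained by moving one point of each orbit and extending equivariantly.
\end{defn}

Admissible sets exist, since a compact set whose translates cover the core lies in the interior of a polytope in $\Omega$. For the same reason, admissibility is preserved by small perturbations. The set $D(V)$ lies in a closed $r$-neighborhood of the core. So it is compact modulo $\Gamma$, and $D(V)\neq\Omega$.

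\begin{lem}\label{faces}
Let $V$ be admissible.
\begin{enumerate}
\item The faces of $D(V)$ form a locally finite family of compact polytopes with vertices in $V$.
\item Let $V'$ be a sufficiently small perturbation of $V$. If some points of $V'$ lie on one face of $D(V')$, then the corresponding points of $V$ lie on one face of $D(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
The closure of $D(V)$ in $\overline\Omega$ is the convex hull of $\overline V\subset V\cup\Lambda$. Its points on $\partial\Omega$ are therefore convex combinations of points of $\Lambda$. It follows that a complete line of $\Omega$ contained in $D(V)$ lies in the core. In particular, $\partial D(V)$ contains no complete line.

Let $V_j\to V$ be a sequence of perturbations, possibly constant. Suppose that $\partial D(V_j)$ contains segments whose lengths tend to infinity. Translate their midpoints into a compact set. A subsequence then converges to a complete line of $\Omega$. This line lies in $D(V)$, because $D(V_j)$ lies in an $\epsilon_j$-neighborhood of $D(V)$ with $\epsilon_j\to0$. It misses the interior of $D(V)$, because each compact subset of that interior is eventually interior to $D(V_j)$. This is a contradiction. So the faces of $D(V')$ have uniformly bounded diameter for $V'$ near $V$.

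A supporting hyperplane that meets $D(V)$ thus contains no point of $\overline V\setminus V$, and (1) follows. If (2) failed along a sequence $V_j\to V$, then after translating we could assume that it fails for a fixed finite subset of $V$. A limit of the corresponding supporting hyperplanes supports $D(V)$ and contains this subset, which is a contradiction.
\end{proof}

The next lemma is an equivariant barycentric subdivision. We need it to control small primes.

\begin{lem}\label{color}
There are an admissible set $V$ and a $\Gamma$-invariant coloring $c:V\to\{0,\dots,n-2\}$ such that the points of $V$ on any face have distinct colors.
\end{lem}

\begin{proof}
Start with any admissible set, and call the faces of its hull \emph{original}. Choose equivariantly a point $b_F$ in the relative interior of each original face $F$, and give it the color $\dim F$. Let $V$ consist of these points and the starting set. Points interior to the hull may be given color $0$, as they stay interior under small perturbations.

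We perturb $V$ by descending induction on $j$, never moving the points of color less than $j$, so as to achieve:

\smallskip
$(*_j)$ On each face there is at most one point of each color $\geq j$, and the points of color $<j$ lie in one original face of dimension $<j$.
\smallskip

Condition $(*_{n-1})$ holds at the start. Assume $(*_{j+1})$ with $j\geq1$. An original face of dimension $\leq j$ contains at most one point of color $j$. Move each $b_F$ with $\dim F=j$ slightly away from a point of the core, equivariantly. The old position of $b_F$ is then interior to the new hull. The vertices of $F$ have not moved, so the whole relative interior of $F$ is interior to the new hull.

By Lemma \ref{faces}(2), a new face has at most one point of each color $\geq j$, and its points of color $<j$ lie in an original face $F$ of dimension $\leq j$. If $\dim F=j$, their convex hull misses the relative interior of $F$, so they lie in a proper face of $F$. This proves $(*_j)$. Condition $(*_1)$ is the lemma.
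\end{proof}

\begin{prop}\label{unimodular}
After passing to a subgroup of finite index in $\Gamma$, there is an admissible set $V$ such that the cone over each face of $D(V)$ is generated by part of a basis of $N$.
\end{prop}

\begin{proof}
Take $V$ as in Lemma \ref{color}. Let $L$ bound the number of faces through a point of $V$, and put $Q=L!$. Replace $\Gamma$ by its subgroup of matrices congruent to the identity modulo $Q$. This does not change $L$. Let $e_0,\dots,e_{n-1}$ be a basis of $N$.

One orbit at a time, we choose equivariantly vectors $u_x\in N\cap\widehat\Omega$ for $x\in V$. We require that $[u_x]$ be very close to $x$, that $u_x\equiv e_{c(x)}\pmod Q$, and that the vectors already chosen on any face form part of a basis.

Let $x$ represent the next orbit. No face contains two points of this orbit, since they have the same color. The faces through $x$ give at most $L$ saturated sublattices $N_i$, spanned by the vectors already chosen on them. Each $N/N_i$ has rank at least $2$. We need
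\begin{equation}\label{primitive}
u_x\notin N_i+pN\qquad\text{for all $i$ and all primes }p.
\end{equation}
For $p\leq L$, this follows from the congruences and the coloring.

Choose $w\in N\cap\widehat\Omega$, outside every $N_i$, with $[w]$ very close to $x$. Only finitely many primes $p>L$ satisfy $w\in N_i+pN$ for some $i$. For $p>L$, a vector space over $\mathbb F_p$ is not a union of $L$ proper subspaces. So there is $u\equiv e_{c(x)}\pmod Q$ satisfying \eqref{primitive} at these finitely many primes. We may also arrange that $u$ and $w$ are linearly independent in each $N/N_i$.

Set $u_x=u+tQw$ with $t\in\ZZ$. For given $i$ and $p>L$, condition \eqref{primitive} excludes at most one class of $t$ modulo $p$. It excludes none unless $p$ divides the nonzero element $u\wedge w$ of $\bigwedge^2(N/N_i)$. Thus only finitely many primes matter, and at each of them at most $L<p$ classes are excluded. The Chinese remainder theorem gives arbitrarily large allowed values of $t$, and $[u_x]\to[w]$ as $t\to\infty$.

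The points $[u_x]$ form a small perturbation of $V$. Lemma \ref{faces}(2) finishes the proof.
\end{proof}

\section{Finite Endomorphisms}

Let $D=D(V)$ be given by Proposition \ref{unimodular}, and let $\sigma\subset\widehat\Omega\cup\{0\}$ be the cone over $D$. The primitive vectors over the vertices of $D$ will be called \emph{boundary vectors}.

The boundary vectors span $N_\RR$. Indeed, $D$ has a face of dimension $n-2$. This face is compact, while $\partial D$ is a topological hypersurface of $\Omega$ without boundary, so $\partial D$ is not contained in its hyperplane. We replace $N$ by the lattice that the boundary vectors generate. This lattice is $\Gamma$-invariant, and the faces remain unimodular. Let $M$ be its dual.

\subsection{The fan}

Let $S\subset M$ be the set of primitive inner normals of the faces of dimension $n-2$. These faces cover $\partial D$. So, inside $\widehat\Omega$, the cone $\sigma$ is cut out by the inequalities $m\geq0$ for $m\in S$. The group $\Gamma$ acts freely on $S$, with finitely many orbits. Fix Euclidean norms on $N_\RR$ and $M_\RR$.

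\begin{lem}\label{estimate}
For each compact set $K\subset\sigma\setminus\{0\}$, there is $c>0$ such that all but finitely many $m\in S$ satisfy $\langle m,x\rangle\geq c|m|$ on $K$.
\end{lem}

\begin{proof}
Let $\mu$ be a limit of $m_j/|m_j|$, for distinct $m_j\in S$. Then $\mu\geq0$ on $\sigma$. The faces defined by the $m_j$ leave every compact subset of $\Omega$, so $\mu$ vanishes at a point $\xi\in\overline D\cap\partial\Omega$. If $\mu$ also vanished at some $x\in D$, the ray $[x,\xi)$ would lie in a face. This contradicts Lemma \ref{faces}. Hence every such $\mu$ is positive on $\sigma\setminus\{0\}$, and the lemma follows by compactness.
\end{proof}

For $m\in S$, put
\[
\sigma_m=\{x\in\sigma:\ \langle m,x\rangle\leq\langle m',x\rangle\text{ for all }m'\in S\}.
\]
By Lemma \ref{estimate}, these cones form a locally finite cover of $\sigma\setminus\{0\}$. Since $\Gamma$ acts cocompactly on $D$ and freely on $S$, each $\sigma_m$ has compact image in $D$. It is locally defined by finitely many inequalities, so it is a rational polyhedral cone. It has dimension $n$, and it meets the boundary of $\sigma$ exactly in $\sigma\cap m^\perp$.

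The cones $\sigma_m$ and their faces form a $\Gamma$-invariant fan $\Sigma$ with finitely many orbits. Let $X_\Sigma$ be the associated torus embedding, with torus $T$. The characters $\chi^m$, for $m\in S$, generate an invertible ideal $\OO(-\widetilde E)$. On the chart of $\sigma_m$, it is generated by $\chi^m$. We note two consequences.
\begin{itemize}
\item The complement of $\widetilde E$ is covered by the charts of the cones $\sigma\cap m^\perp$. It is therefore smooth.
\item The components of $\widetilde E$ correspond to the rays of $\Sigma$ in $\Int\sigma$, so they are complete toric varieties. The function $\min_{m\in S}m$ has the $\sigma_m$ as its maximal domains of linearity, so $\OO(-\widetilde E)$ is ample on each component.
\end{itemize}

\subsection{The quotient}

Define $\ell:T\to N_\RR$ by $|\chi^m|=e^{-\langle m,\ell\rangle}$, and put
\[
\rho=\sum_{m\in S}|\chi^m|^2.
\]
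For $0<\epsilon<1$, let $\widetilde Y_\epsilon$ be the set where $\rho<\epsilon$ inside $(X_\Sigma\setminus T)\cup\ell^{-1}(\Int\sigma)$.

\begin{lem}\label{quotient}
The set $\widetilde Y_\epsilon$ is open in $X_\Sigma$, and $\Gamma$ acts on it freely and properly. The quotients $Y_\epsilon=\widetilde Y_\epsilon/\Gamma$ form a basis of neighborhoods of the compact divisor $E=\widetilde E/\Gamma$.
\end{lem}

\begin{proof}
By Lemma \ref{estimate}, the series $\rho$ converges locally uniformly on $\ell^{-1}(\Int\sigma)$.

Let $z$ lie in the orbit of a nonzero cone $\tau\in\Sigma$. There is a bounded set $B\subset N_\RR$ such that, for every $r>0$, some neighborhood $G$ of $z$ satisfies
\[
\ell(G\cap T)\subset B+\{x\in\tau:|x|\geq r\}.
\]
For large $r$, the right-hand side lies in $\widehat\Omega$ and has relatively compact image in $\Omega$. By Lemma \ref{estimate}, we may also assume that $\langle m,\cdot\rangle\geq|m|$ on it for almost all $m\in S$. So $\rho$ converges uniformly on $G$. At a point of $G\cap T$ with $\rho<1$, all the $\langle m,\ell\rangle$ are positive, and hence $\ell\in\Int\sigma$. This proves that $\widetilde Y_\epsilon$ is open and that $\rho$ is continuous on it.

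We have also seen that each point of $\widetilde Y_\epsilon$ has a neighborhood whose intersection with $T$ has relatively compact image in $\Omega$. Since $T$ is dense and $\Gamma$ acts properly on $\Omega$, it acts properly on $\widetilde Y_\epsilon$. The action is free because $\Gamma$ is torsion-free.

Finally, let $\Delta_m$ be the closure of $\ell^{-1}(\sigma_m)$ in the chart of $\sigma_m$. These sets are compact, they cover $\widetilde Y_\epsilon$, and they form finitely many orbits. For $\epsilon'<\epsilon$, the set $\Delta_m\cap\{\rho\leq\epsilon'\}$ is closed and lies in $\widetilde Y_\epsilon$. So $\rho:Y_\epsilon\to[0,\epsilon)$ is proper. Its zero set is $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1.} The line bundle $\OO(-E)|_E$ is ample. By Grauert's criterion \cite{Gra}, the connected divisor $E$ contracts to a normal point $(X,0)$. Since $Y_\epsilon\setminus E$ is smooth, the singularity is isolated.

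The $q$-th power map of $T$ extends to a finite endomorphism of $X_\Sigma$ of degree $q^n$. It commutes with $\Gamma$ and maps $\widetilde Y_\epsilon$ into itself. The preimage of $\widetilde E$ is $\widetilde E$, as a set. So it induces a finite endomorphism of $(X,0)$ of degree $q^n$. The toric divisor of a boundary vector meets $\widetilde E$ and is not contained in it. The endomorphism ramifies along the image of this divisor, which proves (1).

\emph{Step 2.} The manifold $\widetilde Y_\epsilon\setminus\widetilde E$ contains $\widetilde Y_\epsilon\cap T$ as the complement of a divisor. This open subset is the product of $(S^1)^n$ with the nonempty convex set
\[
\Big\{x\in\Int\sigma:\ \sum_{m\in S}e^{-2\langle m,x\rangle}<\epsilon\Big\}.
\]
Hence $N$ surjects onto $\pi_1(\widetilde Y_\epsilon\setminus\widetilde E)$. Each boundary vector is the class of a small loop around its divisor, so it maps to zero. These vectors generate $N$. Thus $\widetilde Y_\epsilon\setminus\widetilde E$ is simply connected for all $\epsilon$, and $\piloc(X)=\Gamma$. This proves (2).

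\emph{Step 3.} If $X$ were $\QQ$-Gorenstein, it would be klt by Theorem \ref{structure}, and $\Gamma$ would be finite by \cite{Bra}.

By Step 2, the finite covers of $X$ \'etale off $0$ are obtained from the same construction with smaller groups. Such a cover of a cone is a cone. Since $\Gamma$ is residually finite, it is enough to show that $X$ is not a cone when the components of $\widetilde E$ embed in $Y_\epsilon$. The components of $E$ are then simply connected.

Suppose that $X$ is a cone. Its weighted blowup $W$ has quotient singularities and retracts onto a normal irreducible exceptional divisor $F$. Let $Z$ be a common resolution of $W$ and $Y_\epsilon$ over a small neighborhood of $0$, and let $F'\subset Z$ be the strict transform of $F$. We have $\pi_1(Z)=\pi_1(W)=\pi_1(F)$ by \cite[Theorem 7.8]{Kol}, and $\pi_1(F')$ surjects onto this group. So the connected $\Gamma$-cover of $Z$ induced by $\widetilde Y_\epsilon$ stays connected over $F'$. But $F'$ maps into a component of $E$, over which the cover is trivial. This contradiction proves (3).

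\emph{Step 4.} Assume that $\Gamma$ acts irreducibly. A holomorphic vector field on $(X,0)$ lifts to $\widetilde Y_\epsilon\setminus\widetilde E$ for small $\epsilon$. There it has a Laurent expansion
\[
\theta=\sum_{m\in M}\chi^m\partial_{a_m},\qquad a_m\in N_\CC,
\]
where $\partial_a$ is the invariant vector field of $T$ attached to $a$. The vector $a_0$ is $\Gamma$-invariant, so it is zero. If $a_m\neq0$, regularity of $\theta$ gives $\langle m,u\rangle\geq-1$ for all boundary vectors $u$. Hence $m\geq0$ on the convex cone spanned by the limiting directions of boundary vectors.

This cone is nonzero and $\Gamma$-invariant, so it has an interior lattice point $v$, which lies in $\Int\sigma$. Then $\langle m,v\rangle\geq1$ whenever $a_m\neq0$. In other words, every vector field strictly increases the monomial valuation $v$, which is centered at $0$. Formal vector fields are $\widehat\OO_{X,0}$-linear combinations of holomorphic ones, so they increase it too. None of them can have a nonzero eigenvalue, and (4) follows.
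\end{proof}

\begin{proof}[Proof of Theorem \ref{main_intro}]
We may assume that $\Gamma$ is torsion-free and, by adding a trivial summand, that $r\geq3$. The action on $\Sym^2\ZZ^r$ is faithful and projective Anosov, and it preserves the cone of positive definite forms. By Theorem \ref{dgk}, it is convex cocompact on some $\Omega$, and $\Lambda$ consists of forms of rank one. These form a manifold of dimension $r-1<\dim\partial\Omega$. So $\Lambda\neq\partial\Omega$, the action is not cocompact, and Theorem \ref{main} applies.

A cubulated hyperbolic group is virtually a quasiconvex subgroup of a right-angled Coxeter group \cite{Agol,HW}. By \cite{DFWZ}, a reflection representation of the Coxeter group restricts to a projective Anosov representation of this subgroup, provided that the principal minors of its Cartan matrix are nonzero. Choosing such a Cartan matrix with integer entries reduces us to the first assertion.
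\end{proof}

\section{Threefolds}

\begin{proof}[Proof of Theorem \ref{threefold}]
\emph{Step 1.} We first give the examples. The trivial group occurs for $\CC^3$. The group $\ZZ^2$ occurs for the cone over $\PP^1\times E$ in \cite[Example 1.5]{Zh}. Let $\Gamma\subset\SL_2(\ZZ)$ be a Schottky group of rank one or two. It acts on binary quadratic forms. Its action on the disc of positive definite forms is convex cocompact and not cocompact. Theorem \ref{main}, with $n=3$, gives the classes of $\ZZ$ and $F_2$.

\emph{Step 2.} Now let $\phi$ be a ramified endomorphism of a threefold germ $X$, and put $\Pi=\piloc(X)$. If $X$ is $\QQ$-Gorenstein, it is klt and $\Pi$ is finite. Otherwise, take $Y$ and $\psi$ from Theorem \ref{structure}. The fibre $P$ of $Y$ over $0$ is a connected curve, $Y\setminus P$ is smooth, and $\psi^{-1}(P)=P$. After iterating, $\psi$ maps each component of $P$ to itself, with degree $e\geq2$.

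For $y\in P$, let $G_y$ be the fundamental group of $B_y\setminus P$, where $B_y$ is a small conical neighborhood of $y$ in $Y$. Since $Y$ is klt and $P$ has codimension two, $G_y$ is finite \cite{Bra}.

By Whitney stratification, there is a finite set $F\subset P$, meeting every component, such that $P\setminus F$ is smooth and $(Y,P)$ is locally topologically trivial along it. A neighborhood of $P$ is the union of the $B_y$ for $y\in F$ and of one tube around $C\setminus F$ for each component $C$. After removing $P$, this tube is a fibre bundle over $C\setminus F$. Its fibre is connected and has fundamental group $G_y$, for any $y\in C\setminus F$.

Let $G_C\lhd H_C$ be the images in $\Pi$ of the fundamental groups of the fibre and of the bundle. For a point $z$ of the normalization $\widetilde C$, let $H_z\subset H_C$ be the image of the group of the bundle over a small punctured disc at $z$. If $z$ lies over $y$, then $H_z$ is contained in the image of $G_y$, so it is finite. Put
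\[
m_z=[H_z:G_C],\qquad \Delta_C=\sum_z\Big(1-\frac1{m_z}\Big)z.
\]
Then $H_C/G_C$ is a quotient of the orbifold fundamental group of $(\widetilde C,\Delta_C)$.

By van Kampen's theorem, $\Pi$ is the fundamental group of a finite graph of groups. Its vertex groups are the $H_C$ and the images of the $G_y$, and its edge groups are among the $H_z$. Replacing groups by their images here only adds relations that already hold in $\Pi$. If all the $H_C$ are finite, then $\Pi$ is finitely generated and virtually free \cite[II.2.6]{Ser}, and we are done.

\emph{Step 3.} Suppose that some $H_C$ is infinite. Then $\deg(K_{\widetilde C}+\Delta_C)\geq0$. Let $e_z$ be the ramification index of $\psi:\widetilde C\to\widetilde C$ at $z$. The endomorphism of $\Pi$ induced by $\psi$ sends $G_C$ into $G_C$, up to conjugation. It sends a loop winding once around $z$ to a loop winding $e_z$ times around $\psi(z)$. Hence $m_{\psi(z)}$ divides $e_zm_z$. The Hurwitz formula gives
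\[
(1-e)\deg(K_{\widetilde C}+\Delta_C)=\sum_z\Big(\frac{e_z}{m_{\psi(z)}}-\frac1{m_z}\Big)\geq0.
\]
So the degree is zero, and $m_{\psi(z)}=e_zm_z$ for all $z$. The orbifold group is therefore virtually $\ZZ^2$. Since $G_C$ is finite, $H_C$ is virtually abelian of rank at most two. It remains to show that $\Pi=H_C$.

\emph{Step 4.} The backward orbit of each $z\in\widetilde C$ is infinite. Otherwise it would contain a periodic point with $e_z=e$, contradicting the equalities $m_{\psi(z)}=e_zm_z$. So every $y\in C$ equals $\psi^k(y')$ for some $k$ and some $y'\in C\setminus F$. The map of germs $(Y,y')\to(Y,y)$ is finite and surjective, and $P$ has one branch at $y'$. Hence $P$ has one branch at $y$. As $P$ is connected, $P=C$.

Let $H\subset G_y$ be the image of the group of the bundle over the punctured branch at $y$. Let $B'\to B_y$ be the finite normal cover, \'etale off $P$, that corresponds to $H$. The group $G_{y'}$ comes from a fibre of the tube, so $\psi^k$ maps it into $H$, up to conjugation. Thus $\psi^k$ lifts to a finite surjective map of germs $(Y,y')\to B'$. It follows that the preimage of $P$ in $B'$ has one branch.

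The branches of this preimage correspond to the components of the preimage of the tube, and hence to the double cosets $H\backslash G_y/H$. Therefore $H=G_y$ for every $y$. By van Kampen's theorem, $\Pi=H_C$.
\end{proof}

\begin{thebibliography}{BdFFU}

\bibitem[Agol]{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[Art]{Art} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BdFF]{BdFF} S. Boucksom, T. de Fernex and C. Favre, \emph{The volume of an isolated singularity}, Duke Math. J. 161 (2012).

\bibitem[BdFFU]{BdFFU} S. Boucksom, T. de Fernex, C. Favre and S. Urbinati, \emph{Valuation spaces and multiplier ideals on singular varieties}, in Recent advances in algebraic geometry, Cambridge Univ. Press, 2015.

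\bibitem[Bra]{Bra} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).

\bibitem[BH]{BH} A. Broustet and A. H\"oring, \emph{Singularities of varieties admitting an endomorphism}, Math. Ann. 360 (2014).

\bibitem[Bus]{Bus} H. Busemann, \emph{The geometry of geodesics}, Academic Press, 1955.

\bibitem[DGK]{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompact actions in real projective geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[DFWZ]{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem[Elk]{Elk} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).

\bibitem[Fav]{Fav} C. Favre, \emph{Holomorphic self-maps of singular rational surfaces}, Publ. Mat. 54 (2010).

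\bibitem[Gra]{Gra} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).

\bibitem[HW]{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[KWY]{KWY} T. Kawakami, J. Witaszek and S. Yoshikawa, \emph{Endomorphisms and higher Du Bois singularities}, arXiv:2612.29848.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem[Loo]{Loo} E. Looijenga, \emph{Compactifications defined by arrangements, II}, Duke Math. J. 119 (2003).

\bibitem[Nak]{Nak} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Rees]{Rees} D. Rees, \emph{Izumi's theorem}, in Commutative algebra (Berkeley, 1987), Springer, 1989.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Tsu]{Tsu} H. Tsuchihashi, \emph{Higher dimensional analogues of periodic continued fractions and cusp singularities}, T\^ohoku Math. J. 35 (1983).

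\bibitem[Wah]{Wah} J. Wahl, \emph{A characteristic number for links of surface singularities}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Yos21]{Yos21} S. Yoshikawa, \emph{Structure of Fano fibrations of varieties admitting an int-amplified endomorphism}, Adv. Math. 391 (2021).

\bibitem[Yos22]{Yos22} S. Yoshikawa, \emph{Singularities of non-$\QQ$-Gorenstein varieties admitting a polarized endomorphism}, Int. Math. Res. Not. (2022), no. 13.

\bibitem[Yos26]{Yos26} S. Yoshikawa, \emph{Construction of log Calabi--Yau boundaries from int-amplified endomorphisms}, arXiv:2610.09437.

\bibitem[Zh]{Zh} Y. Zhang, \emph{On isolated singularities with a noninvertible finite endomorphism}, arXiv preprint, 2015.

\end{thebibliography}

\end{document}
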